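\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=1in,bottom=1in,left=.75in,right=.75in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Q{\mathcal Q}
\def\G{\mathcal G}
\def\Lc{\mathcal L}
\def\Rc{\mathcal R}
\def\Tc{\mathcal T}
\def\Ac{\mathcal A}
\def\bW{\mathbf W}
\def\gf{\mathfrak g}
\def\ii{\mathrm i}
\def\one{\mathbf 1}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}
\title{The continuum limit of the mixing field of the Vertex Reinforced Jump Process in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the continuum limit, in the whole plane, of the field $e^u$ of the $H^{2|2}$ sigma model, which is the mixing field of the Vertex Reinforced Jump Process (VRJP). For a suitable weight $W(\varepsilon)\sim\frac1{2\pi}\log\frac1\varepsilon$, the field on $\varepsilon\Z^2$ converges in law as a random measure when $\varepsilon\to0$, without extraction of a subsequence. The limit is rotation invariant, and it is the same for all periodic finite range lattices with the quarter-turn symmetry. It is non-degenerate and asymptotically free: its fluctuations at a small scale $\delta$ are asymptotically Gaussian, with variance of order $1/\log(1/\delta)$. The proof rests on the finitely dependent random potential of Sabot, Tarr\`es and Zeng.
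\end{abstract}

\section{Introduction}

This paper constructs a two-dimensional continuum limit for the random environment of the Vertex Reinforced Jump Process (VRJP). By a theorem of Sabot and Tarr\`es \cite{ST}, this environment is the horospherical field $(e^{u_x})$ of the supersymmetric hyperbolic sigma model $H^{2|2}$, introduced by Zirnbauer \cite{Z} and analysed by Disertori, Spencer and Zirnbauer \cite{DSZ}. Dimension two is critical for sigma models. Polyakov's perturbative computation \cite{Pol}, transposed to $H^{2|2}$, predicts that a weight $W$ acts at distance $L$ like the weight $W-\frac1{2\pi}\log L$. One therefore expects a non-trivial limit when the weight diverges logarithmically with the inverse mesh.

Continuum limits of this model have been obtained in two exactly solvable settings. On the line, Lupu, Sabot and Tarr\`es \cite{LST} showed that the field converges to a geometric Brownian motion. Rapenne and Sabot \cite{RS} treated the associated Green function on the line and on the circle, and raised the question of continuous versions in higher dimension. On the hierarchical lattice, Huang, Wang and Zeng \cite{HWZ} obtained a limiting random measure by inverting the exact coarse-graining of \cite{DMR}. No such identity is available on $\Z^2$, where the results of Sabot \cite{S} and of Kozma and Peled \cite{KP} give polynomial decay of the field at fixed weight. For spherical targets, the hierarchical limit is due to Gaw\c edzki and Kupiainen \cite{GK}, and a construction for the nearest neighbour $O(3)$ model appears in the recent preprint \cite{OAI}; we do not use these two works.

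We prove in Theorem~\ref{main} that the measure $\sum_x e^{u_x}\delta_{\varepsilon x}$, suitably normalized, has a non-degenerate limit in law along a curve $W(\varepsilon)\sim\frac1{2\pi}\log\frac1\varepsilon$. The limit is rotation invariant and does not depend on the lattice. The result concerns the mixing field, that is, one row of the Green function. We do not treat the whole operator, the trajectories of the process, or the decay of the limit at infinity.

The main tool is the representation, due to Sabot, Tarr\`es and Zeng \cite{STZ}, of $e^u$ by a Schr\"odinger operator with a finitely dependent potential $\beta$. We use it in three ways. First, the law of $\beta$ is stable under Schur complements, and this expresses the derivative of an observable in an edge weight through the square of an electrical current. Second, finite dependence gives a law of large numbers for these squares. It shows that any symmetric periodic change of the weights has the same effect as a change of $W$, up to an arbitrary power of $1/W$. Third, the conditional law of the field in a box is explicit, and this controls the exceptional boxes. Every estimate on the regularity of the field is thus made at scales polynomial in $W$, although the limit lives at exponential scales.

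Several ideas are borrowed. Monotonicity in the weights is a theorem of Poudevigne \cite{P}, which our derivative formula refines. Comparing two partial derivatives and integrating along curves goes back to Aizenman and Grimmett \cite{AG}. Defining a running coupling in finite volume is the method of L\"uscher, Weisz and Wolff \cite{LWW}.

Section~\ref{s:limit} states the main result. Section~\ref{s:beta} explains the link with the random potential and states two intermediate results, Theorem~\ref{comp} on the comparison of lattices and Theorem~\ref{run} on the running coupling. They are proved in Sections~\ref{s:comp} and~\ref{s:run}, and Theorem~\ref{main} is deduced in Section~\ref{s:main}. Two appendices contain the elliptic estimates and the infinite volume limit.

\section{The continuum limit}\label{s:limit}

\subsection{The mixing field}

A \emph{network} is a finite set $V$ with symmetric weights $\bW=(W_{xy})$, where $W_{xy}\ge0$ and $W_{xx}=0$, such that the graph of positive weights is connected. The VRJP jumps from $x$ to $y$ at rate $W_{xy}$ times one plus the time already spent at $y$. Started at $o$ and suitably time changed, it is a mixture of Markov processes with rates $\frac12W_{xy}\psi_y/\psi_x$, see \cite{ST}. The field $\psi=e^u$ satisfies $u_o=0$ and has law
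\begin{equation}\label{Q}
\Q_o(du)=e^{-\sum_xu_x-\sum_{\{x,y\}}W_{xy}(\cosh(u_x-u_y)-1)}
\Big(\sum_{T}\prod_{\{x,y\}\in T}W_{xy}e^{u_x+u_y}\Big)^{1/2}\prod_{x\ne o}\frac{du_x}{\sqrt{2\pi}},
\end{equation}
where $T$ runs over spanning trees. We identify $\R^2$ with $\mathbb C$ and $\Z^2$ with $\Z[\ii]$.

\begin{defi}
A family $a=(a_{xy})$ of symmetric non-negative weights on $\Z^2$ is \emph{admissible} if it has finite range, is connected, and is invariant under the quarter turn $x\mapsto\ii x$ and under translations by $p\Z^2$ for some integer $p\ge1$.
\end{defi}

For $W>0$, the VRJP on $\Z^2$ with weights $Wa$, started at $0$, also has a mixing field $\psi$ \cite{SZ}. It is the limit of the fields \eqref{Q} on large tori, see Appendix~\ref{a:vol}. When $a$ is omitted, it is the nearest neighbour family with unit weights.

\subsection{Main result}

Let $\gf(z)=e^{-|z|}/2\pi$. Let $\mathcal M$ be the space of positive measures $\mu$ on $\R^2$ with $\int\gf\,d\mu=1$, with the topology of weak convergence of the probability measures $\gf\mu$. For the field with weights $Wa$, set
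\[
\mu_\varepsilon^{Wa}=\frac{\sum_x\psi_x\,\delta_{\varepsilon x}}{\sum_x\psi_x\,\gf(\varepsilon x)}\in\mathcal M .
\]
The denominator is a.s.\ finite because $\E\psi_x=1$.

\begin{thm}\label{main}
There exist a random element $\mu$ of $\mathcal M$ and a function $W(\varepsilon)\sim\frac1{2\pi}\log\frac1\varepsilon$ with the following properties.
\begin{enumerate}[i)]
\item The measures $\mu_\varepsilon^{W(\varepsilon)}$ converge in law to $\mu$ as $\varepsilon\to0$.
\item The law of $\mu$ is invariant under all rotations about the origin.
\item For every admissible $a$ there is $W_a(\varepsilon)\asymp\log\frac1\varepsilon$ such that $\mu_\varepsilon^{W_a(\varepsilon)a}$ converges in law to the same $\mu$.
\item Let $X$ be independent of $\mu$ with density $\gf$, let $h$ be bounded and Lipschitz with $\int h\gf=0$, and set
\[
Y_\delta=\frac{\int(h\gf)(X+z/\delta)\,\mu(dz)}{\int\gf(X+z/\delta)\,\mu(dz)} .
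\]
As $\delta\to0$, $\sqrt{\log(1/\delta)}\,Y_\delta$ converges in law to a centered Gaussian variable with variance
\[
\iint(h\gf)(z)\,(h\gf)(z')\log\frac1{|z-z'|}\,dz\,dz' .
\]
\end{enumerate}
\end{thm}

Property iv) is asymptotic freedom. It shows that $\mu$ is neither Lebesgue measure nor a point mass, which are the limits obtained when $W$ is sent to $\infty$ or to $0$ before $\varepsilon\to0$. It also shows that the law of $\mu$ is invariant under no non-trivial dilation.

\section{Link with the random potential and comparison of lattices}\label{s:beta}

\subsection{The random potential: definition and main properties}

Consider a network, and regard $\psi$ as defined up to a positive factor. By \eqref{Q}, $\Q_x=(\psi_x/\psi_o)\Q_o$. For a probability vector $g$ we set
\[
\Q_g=\sum_xg_x\Q_x=\frac{\scal g\psi}{\psi_o}\,\Q_o ,
\]
with expectation $\E_g$. Define
\[
\beta_x=\frac12\sum_yW_{xy}\frac{\psi_y}{\psi_x},\qquad H=2\beta-\bW,\qquad c_{xy}=W_{xy}\psi_x\psi_y .
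\]
Then $H\psi=0$, and $\psi H\psi$ is the Laplacian $(\Lc_cv)_x=\sum_yc_{xy}(v_x-v_y)$. We write $\Rc(x,y)$ for the effective resistance of the conductances $c$.

We recall the results of \cite{STZ}. The probability measure $\nu^{\bW}$ on $\R^V$ with density proportional to $\one_{\{2\beta-\bW>0\}}\,e^{-\sum\beta_x}\det(2\beta-\bW)^{-1/2}$ satisfies, for $\theta_x>-1$,
\begin{equation}\label{laplace}
\int e^{-\scal\theta\beta}\,d\nu^{\bW}
=\exp\Big(-\sum_{\{x,y\}}W_{xy}\big(\sqrt{(1+\theta_x)(1+\theta_y)}-1\big)\Big)\prod_x\frac1{\sqrt{1+\theta_x}} .
\end{equation}
Under $\nu^{\bW}$, the row $o$ of $(2\beta-\bW)^{-1}$ has law $\Q_o$. Conversely, under $\Q_o$, the vector $\beta$ has law $\nu^{\bW}$ once an independent Gamma$(\frac12,1)$ variable is added to $\beta_o$. By \eqref{laplace}, the marginal of $\nu^{\bW}$ on a set depends only on the edges meeting that set, and the restrictions of $\beta$ to disjoint sets not joined by edges are independent.

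For $\emptyset\ne B\subset V$ and $U=V\setminus B$, the matrix $H_{UU}$ is positive definite and its inverse has non-negative entries. Let $\G_B=\sigma(\beta_x,x\in U)$, let $\bW^B$ be the off-diagonal part of $\bW_{BB}+\bW_{BU}H_{UU}^{-1}\bW_{UB}$, and for $f\in\R^V$ let $f^B=f_B+\bW_{BU}H_{UU}^{-1}f_U$. Elimination of the variables in $U$ gives, with $c^B_{xy}=W^B_{xy}\psi_x\psi_y$,
\begin{equation}\label{schur}
\scal f\psi=\scal{f^B}{\psi_B},\qquad\quad \Lc_cv=f\psi\ \Longrightarrow\ \Lc_{c^B}v_B=f^B\psi_B .
\end{equation}
In particular $c$ and $c^B$ have the same effective resistances on $B$. The next lemma is a form of the conditioning property of \cite{SZ,LW}.

\begin{lem}\label{cond}
Under $\Q_g$ and given $\G_B$, the field $\psi_B$ has the law $\Q_{\hat g}$ of the network $(B,\bW^B)$, where $\hat g=g^B/\|g^B\|_1$.
\end{lem}

\begin{proof}
The determinant of $2\beta-\bW$ is that of its block $UU$ times that of the Schur complement, and the positivity condition factorizes likewise. So under $\nu^{\bW}$, given $\beta_U$, the Schur complement is distributed as $2\beta-\bW^B$ under $\nu^{\bW^B}$. Its inverse is the block $BB$ of $(2\beta-\bW)^{-1}$. This proves the lemma for $\Q_o$ with $o\in B$. Now multiply by the density $\scal{g^B}{\psi_B}/\psi_o$.
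\end{proof}

For a pair $e=\{x,y\}$, set
\[
t_e=u_y-u_x,\qquad w_e=W^{\{x,y\}}_{xy}=\frac1{\psi_x\psi_y\Rc(x,y)}\ge W_{xy}.
\]
Let $n_w$ be the centered Gaussian density of variance $1/w$, and let $z(t)=2\sinh(t/2)$. Under $\Q_x$ and given $\G_e$, the variable $t_e$ has density $e^{-t/2}n_{w_e}(z(t))$. Symmetrizing, we find that under every $\Q_g$
\begin{equation}\label{normal}
\sqrt{w_e}\,|z(t_e)|\ \text{ is distributed as the modulus of a standard Gaussian variable.}
\end{equation}
The next lemma uses this fact in the spirit of the Ward identities of \cite{DSZ}.

\begin{lem}\label{osc}
Let $B\subset V$ and $Z_B=\max_B\psi/\min_B\psi$. Suppose that all effective resistances of the weights $\bW_{BB}$ are at most $r$. Then
\[
\Q_g(Z_B>1+4y\sqrt r)\le2|B|e^{-y^2/2}\qquad\text{for }0<y\sqrt r\le1/4 .
\]
For each $k$ there is $C_k$ such that $\E_gZ_B^k\le C_k|B|$ whenever $r\le1/C_k$.
\end{lem}

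\begin{proof}
Since $\bW^B\ge\bW_{BB}$, Lemma~\ref{cond} reduces us to $V=B$ and to $\Q_o$, with $\psi_o=1$. Put $\chi=1/\psi$. For $e=\{o,x\}$ the variable in \eqref{normal} is $|\chi_x-1|/\sqrt{\Rc(o,x)}$, and $\Rc(o,x)\le r\max\chi^2$. If all these variables are at most $y$, then $M=\max|\chi-1|$ satisfies $M\le y\sqrt r(1+M)$, whence $Z_B\le1+4y\sqrt r$.

An integration by parts in $t_e$, together with $\chi_x/w_e=\Rc(o,x)$, gives
\[
\E_o\chi_x^k=\E_o\chi_x^{k-2}+(2k-1)\,\E_o[\chi_x^{k-2}\Rc(o,x)] .
\]
Thomson's principle, applied to the unit current of the weights $\bW$, bounds $\Rc(o,x)$ by $r$ times a deterministic convex combination of products $\chi_{x'}\chi_{x''}$. By H\"older's inequality the finite numbers $M_k=\max_x\E_o\chi_x^k$ satisfy $M_k\le M_{k-2}+(2k-1)rM_k$ for $k\ge2$. They are therefore bounded for small $r$. Finally $\E_o\psi_x^{k+1}=\E_o\chi_x^k$, by the change $t\mapsto-t$, and $Z_B^k\le\sum_x(\psi_x^{2k}+\chi_x^{2k})$.
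\end{proof}

\subsection{The derivative in an edge weight}

Let $\mathcal F$ be the set of $F\in C^2([-1,1])$ with $F(0)=F'(0)=0$ and $1\le F''\le3$. For a probability vector $g$, a vector $f$ with $|f|\le g$, and $F\in\mathcal F$, set
\[
Y=\frac{\scal f\psi}{\scal g\psi},\qquad\Phi(\bW)=\E_gF(Y)=\E_o\big[\scal g\psi F(Y)\big]\quad(\psi_o=1).
\]
Note that $\E_gY=\sum f_x$ does not depend on $\bW$. The function $(y,y')\mapsto y'F(y/y')$ is Lipschitz on $\{|y|\le y'\}$, and $\E_o\psi_x=1$. Hence, uniformly in the network,
\begin{equation}\label{lip}
\Phi\text{ is Lipschitz in }(f,g)\text{ for the }\ell^1\text{ norm.}
\end{equation}
Define a charge $\sigma$ of total mass zero, its potential $v$, and $J_e$ for $e=\{x,y\}$ by
\[
\sigma=\frac{(f-Yg)\psi}{\scal g\psi},\qquad\Lc_cv=\sigma,\qquad J_e=\psi_x\psi_y\nabla_ev,\qquad\nabla_ev=v_y-v_x .
\]
Neither $\sigma$ nor $J$ depends on the normalization of $\psi$, and $\|\sigma\|_1\le2$. If $r$ bounds the effective resistances of $\bW$, comparison of energies gives
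\begin{equation}\label{energy}
Z_V^{-2}\scal\sigma{\Lc_{\bW}^{-1}\sigma}\le\sum_eW_eJ_e^2\le Z_V^2\scal\sigma{\Lc_{\bW}^{-1}\sigma},\qquad\scal\sigma{\Lc_{\bW}^{-1}\sigma}\le r\|\sigma\|_1^2 .
\end{equation}

\begin{prop}\label{deriv}
If $W_e>0$, then
\[
\frac{\partial\Phi}{\partial W_e}=-\frac12\E_g\big[F''(Y)\,\kappa_eJ_e^2\big],\qquad
\kappa_e=\cosh\frac{t_e}2\int_0^\infty\Big(\cosh^2\frac{t_e}2+\frac r{2w_e}\Big)^{-3/2}e^{-r}dr .
\]
\end{prop}

We have $0<\kappa_e\le1$. Moreover $\kappa_e$ is a locally Lipschitz function of $(t_e^2,1/w_e)\in[0,\infty)^2$, equal to $1$ at the origin. The proposition contains the fact, proved in \cite{P}, that $\Phi$ decreases with the weights.

\begin{proof}
Take $B=e=\{x,y\}$. Under $\Q_x$ the law of $\beta_U$ does not depend on $W_e$, and $w=w_e$ is $W_e$ plus a function of $\beta_U$. The conditional expectation of $\scal g\psi F(Y)$ given $\beta_U$ is
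\[
\int\mathsf A(t)F(Y(t))\,n_w(z(t))\,dt,\qquad \mathsf A=g^B_xe^{-t/2}+g^B_ye^{t/2},\qquad\mathsf AY=f^B_xe^{-t/2}+f^B_ye^{t/2}.
\]
Both $\mathsf A$ and $\mathsf AY$ are annihilated by $\partial_t^2-\frac14$, so that $(\partial_t^2-\frac14)(\mathsf AF(Y))=\mathsf AF''(Y)Y'^2$. Set
\[
\Xi(t)=-\int_t^\infty2\sinh\frac{s-t}2\;\partial_wn_w(z(s))\,ds .
\]
Then $(\partial_t^2-\frac14)\Xi=-\partial_wn_w(z(t))$. Since $\int e^{\pm s/2}n_w(z(s))ds=1$ for all $w$, the function $\Xi$ is even. For $t\ge0$, use $-\partial_wn_w=n_w''/2w^2$ and integrate by parts in the variable $z(s)$:
\[
\Xi(t)=\frac1{2w^2}\int_{z(t)}^\infty\frac{\cosh(t/2)}{(1+z^2/4)^{3/2}}\,(-n_w'(z))\,dz=\frac{\kappa_e}{2w^2}\,n_w(z(t)).
\]
The last step is the substitution $r=w(z^2-z(t)^2)/2$. After two integrations by parts in $t$, the $w$-derivative of the conditional expectation is therefore $-\int\mathsf AF''(Y)Y'^2\,\Xi\,dt$. By \eqref{schur},
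\[
Y'=\frac{(f^B_y-Yg^B_y)\psi_y}{\scal g\psi}=w\psi_x\psi_y(v_y-v_x)=wJ_e .
\]
As $|Y'|\le2$ and $w\ge W_e$, we may differentiate under the expectation over $\beta_U$.
\end{proof}

\subsection{Comparison of two lattices and the running coupling}

For $N\in\Z[\ii]$ let $\T_N=\Z[\ii]/N\Z[\ii]$. We always take $N$ to be a multiple of the periods of the weights under consideration. A probability vector $g$ on $\T_N$ is \emph{$L$-slow} if $|N|>L$ and $|\log(g_x/g_y)|<1/L$ for all nearest neighbours $x,y$.

\begin{thm}\label{comp}
Let $a^0,a^1$ be admissible. There is $C$ such that, for every $K$, the following holds for some $A\ge K$ and all large $W$. There exist $W^+,W^-\in[W/C,CW]$ such that
\[
\Phi(W^+a^1)-W^{-K}\le\Phi(Wa^0)\le\Phi(W^-a^1)+W^{-K}
\]
for every torus, every $W^A$-slow $g$, every $|f|\le g$ and every $F\in\mathcal F$. If in addition $|N|\le W^{A'}$, with $W$ large in terms of $A'$, then $|\Phi(W^\pm a^1)-\Phi(Wa^0)|\le W^{-K}$.
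\end{thm}

The numbers $W^\pm$ do not depend on the size of the torus, so they can be computed on a small one. For this, take nearest neighbour weights $W$ on $\T_N$ and $g$ uniform, and set
\[
S(N,W)=\E_g\left|\frac{\sum_xe^{2\pi\ii\,\mathrm{Re}(x/N)}\psi_x}{\sum_x\psi_x}\right|^2,\qquad\Theta(N,W)=\frac1{4\pi^2S(N,W)} .
\]
The quantity $S$ is the sum of two functionals $\Phi$ with $F(y)=y^2$.

\begin{thm}\label{run}
There is an absolute constant $C_0$ such that, for every $A'$, all large $W$, and $W\le|N|\le W^{A'}$,
\[
\Big|\Theta(N,W)-W+\frac{\log|N|}{2\pi}\Big|\le C_0,\qquad|\partial_W\Theta(N,W)-1|\le\frac{C_0}W .
\]
\end{thm}

\section{Proof of Theorem~\ref{comp}}\label{s:comp}

\subsection{Notation and elliptic estimates}

Let $\Gamma=p\Z^2$ be a common period lattice and $E$ the union of the supports of $a^0$ and $a^1$. Put $b=a^1-a^0$ and $a=a^s=a^0+sb$, with $0<s<1$. All constants are uniform in $s$. Throughout the paper $\eta=W^{-2/5}$. A quantity, or an event through its probability, is \emph{negligible} if it is $O(W^{-k})$ for every $k$, uniformly in $s$, in the network and in $g$.

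Since $a\ge a^0/2$ or $a\ge a^1/2$, any two nearest neighbours are joined by a path of length at most $C$ on which $a\ge1/C$. Fix such paths. In particular, for $e\in E$ or $e$ a nearest neighbour pair,
\begin{equation}\label{ell}
(\nabla_ev)^2\le C\sum_{\mathrm{dist}(e',e)\le C}a_{e'}(\nabla_{e'}v)^2 .
\end{equation}
Let $\Lambda_R(z)=(z+[-R,R]^2)\cap\Z^2$, and let $\Lambda_R^+(z)$ be this box together with the paths of its nearest neighbour pairs. The resistances of $Wa$ in $\Lambda_R^+(z)$ are at most $C(\log R)/W$. By Lemma~\ref{osc}, if $R$ is at most a fixed power of $W$, then
\begin{equation}\label{flat}
\{Z_{\Lambda_R^+(z)}>1+\eta\}\ \text{ is negligible.}
\end{equation}
A network \emph{contains} a box if the edges meeting the box, and their weights, are those of $Wa$. Set
\[
\|v\|_{R,z}^2=R^{-2}\sum_{e\cap\Lambda_R(z)\ne\emptyset}a_e(\nabla_ev)^2 .
\]
We omit $z$ when $z=0$. The \emph{harmonic replacement} of $v$ in a box is harmonic there and equals $v$ elsewhere. Suppose two systems of conductances are comparable to multiples of $a$ and are proportional to each other up to factors $1+O(\delta)$. Then the two replacements of $v$ in $\Lambda_R$ differ by $O(\delta)\|v\|_R$ in the norm $\|\cdot\|_R$, as one sees by testing both equations against the difference.

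\begin{lem}\label{elliptic}
There are $\alpha\in(0,1)$ and $C$ such that the following holds for $R\ge C$.
\begin{enumerate}[i)]
\item If $c$ is within a factor $4$ of a multiple of $a$ and $v$ is $c$-harmonic in $\Lambda_R$, then $|\nabla_ev|\le CR^{-\alpha}\osc_{\Lambda_R}v$ for $e\subset\Lambda_{R/2}$.
\item For $q\in\R^2$, let $\phi_q$ be the $a$-harmonic function, unique up to a constant, such that $\phi_q(x)-q\cdot x$ is $\Gamma$-periodic. Then $|\nabla_e\phi_q|\le C|q|$, and $\sum_{e\in E/\Gamma}a_e(\nabla_e\phi_q)^2=\bar a|q|^2$ with $\bar a\ge1/C$.
\item If $v$ is $a$-harmonic in $\Lambda_R$ and $\|v\|_R\le1$, there are vectors $q(z)$, $z\in\Gamma\cap\Lambda_{R/4}$, such that for $e\subset\Lambda_{R/3}$
\[
|q(z)|\le C,\qquad|q(z)-q(z')|\le C\frac{|z-z'|}R,\qquad|\nabla_e(v-\phi_{q(z)})|\le C\frac{1+\mathrm{dist}(e,z)}R .
\]
\end{enumerate}
\end{lem}

These estimates are classical; a proof is given in Appendix~\ref{a:ell}.

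\subsection{A law of large numbers for the squared currents}

By Proposition~\ref{deriv}, we have to compare $\sum b_e\kappa_eJ_e^2$ with $\sum a_e\kappa_eJ_e^2$. Locally these sums are proportional, to any order in $\eta$.

\begin{lem}\label{lln}
For each $j\ge0$ there are $A_j,C_j$ with the following property. For large $W$ and $s\in(0,1)$ there exist $R\le W^{A_j}$, a real $\lambda$, and a quarter-turn invariant function $\vartheta:E\to[0,C_jR^{-2}]$, supported in $\Lambda_{R/2}$, with $\sum_{z\in\Gamma}\vartheta_{e-z}=1$, such that the form
\[
\Tc(v)=\psi_0^{-4}\sum_{e=\{x,y\}}\vartheta_e\,(b_e-\lambda a_e)\,\kappa_e\,(\psi_x\psi_y\nabla_ev)^2
\]
satisfies, in any network containing $\Lambda_{2R}$ and outside a negligible event,
\begin{equation}\label{ind}
|\Tc(v)|\le C_j\,\eta^j\,\|v\|_R^2\qquad\text{for all $v$ that are $c$-harmonic in }\Lambda_R .
\end{equation}
Moreover $|\lambda|\le C$ with $C$ independent of $j$, and $R\ge W$ if $j\ge1$.
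\end{lem}

\begin{proof}
For $j=0$, take $\lambda=0$ and $R$ a large constant. Define $\vartheta$ by sharing each edge equally among the points of $\Gamma$ closest to its midpoint. Then \eqref{ind} follows from \eqref{ell} and \eqref{flat}.

Suppose the lemma holds for $j$, with data $(\rho,\lambda,\vartheta)$, and put $\delta=\eta^j$. Constants may now depend on $j$. Choose powers $\ell',\ell,R$ of $W$ with
\[
\ell'^{\,\alpha}\ge W^{j+1}\rho,\qquad\ell^\alpha\ge W^{j+1}\ell',\qquad R=W^2\ell .
\]
Below $z$ ranges over $\Gamma\cap\Lambda_{R/4}$, and $\avg$ is the average over these points. Let $\Tc_z$ be the form of step $j$ centered at $z$. Discarding a negligible event, we assume that $Z_{\Lambda^+_{3R/2}}\le1+\eta$ and that all the $\Tc_z$ satisfy \eqref{ind}.

\emph{Step 1: replacing $\Tc_z$ by a local function of $\beta$.} Let $\psi^z$ solve $H\psi^z=0$ in $\Lambda_\ell(z)$ and equal $1$ outside. It depends only on the restriction of $\beta$ to $\Lambda_\ell(z)$. The ratio $\psi^z/\psi$ is $c$-harmonic in this box, and by the maximum principle it lies within a factor $1+\eta$ of $1/\psi_z$ there. By Lemma~\ref{elliptic}~i), $\psi^z$ is proportional to $\psi$ on $\Lambda_{2\ell'}(z)$ up to factors $1+O(W^{-j-1})$.

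Let $\{x,y\}$ be an edge of $E$ in $\Lambda_\rho(z)$. Shorting the complement of $\Lambda_{\ell'}(z)$ changes $\Rc(x,y)$ by a factor $1+O(W^{-j-1})$. Indeed, the potentials of the two unit currents from $x$ to $y$ have oscillation at most $\Rc(x,y)$. Their difference is harmonic in $\Lambda_{\ell'}(z)$, so Lemma~\ref{elliptic}~i) applies.

Define $\hat\Tc_z(v)$ by making three changes in $\Tc_z(v)$. Replace $\psi$ by $\psi^z$. Compute the resistances entering $\kappa_e$ with the conductances $c^z_{xy}=Wa_{xy}\psi^z_x\psi^z_y$, shorted outside $\Lambda_{\ell'}(z)$. Replace $v$ by its $c^z$-harmonic replacement in $\Lambda_\rho(z)$. The quadratic form $\hat\Tc_z$ is a function of $\beta$ on $\Lambda_\ell(z)$. If $P_z$ denotes $c$-harmonic replacement in $\Lambda_\rho(z)$, we have shown that for every function $v$
\begin{equation}\label{hat}
\hat\Tc_z(v)=\Tc_z(P_zv)+O(\eta\delta)\|v\|^2_{\rho,z},\qquad\text{hence}\qquad|\hat\Tc_z(v)|\le C\delta\|v\|_{\rho,z}^2 .
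\end{equation}

\emph{Step 2: averaging.} Let $M_z$ be the symmetric $2\times2$ matrix of the form $q\mapsto\hat\Tc_z(\phi_q)$, replaced by $0$ if its norm exceeds $C'\delta$. By \eqref{hat} we can choose $C'$ so that this replacement never occurs on our event.

Suppose first that $\beta$ has law $\nu^{\bW}$. By \eqref{laplace}, the law of $M_z$ depends neither on $z$ nor on the ambient network, and it is invariant under conjugation by the quarter turn. Hence $\E M_z=\mathsf m\,\mathrm{Id}$, where $\mathsf m=\mathsf m(W,s)$ and $|\mathsf m|\le C'\delta$. Moreover, matrices indexed by points at mutual distances at least $4\ell$ are independent. Partition the points $z$ into rectangles with sides between $W\ell$ and $2W\ell$. Each rectangle splits into $O(\ell^2)$ families of at least $W^2/C$ independent matrices. By Hoeffding's inequality, outside a negligible event,
\begin{equation}\label{rect}
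\text{the average of $M_z$ over each rectangle is }\mathsf m\,\mathrm{Id}+O(\eta\delta).
\end{equation}
Under $\Q_o$, the vector $\beta$ differs from a sample of $\nu^{\bW}$ at one site. This affects a fraction $O(W^{-2})$ of the matrices of a rectangle. So \eqref{rect} also holds under every $\Q_g$.

\emph{Step 3: the gain of a factor $\eta$.} Let $v$ be $c$-harmonic in $\Lambda_R$ with $\|v\|_R=1$. Its $a$-harmonic replacement $v^0$ in $\Lambda_R$ satisfies $\|v-v^0\|_R\le C\eta$. Apply Lemma~\ref{elliptic}~iii) to $v^0$. Since $\avg\|\cdot\|^2_{\rho,z}\le C\|\cdot\|_R^2$, we get
\[
\avg\|v-\phi_{q(z)}\|_{\rho,z}^2\le C\eta^2 .
\]
Also $P_zv=v$, and $q(z)$ varies by $O(1/W)$ on a rectangle. Thus \eqref{hat}, \eqref{rect} and the Cauchy--Schwarz inequality give
\[
\avg\Tc_z(v)=\avg\,q(z)\cdot M_zq(z)+O(\eta\delta)=\mathsf m\avg|q(z)|^2+O(\eta\delta).
\]
Let $\mathcal S_z$ be defined like $\Tc_z$, with $a$ in place of $b-\lambda a$. On our event $\kappa_e=1+O(\eta)$, so Lemma~\ref{elliptic}~ii) gives
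\[
\avg\mathcal S_z(v)=\bar a\avg|q(z)|^2+O(\eta).
\]
Set $\lambda'=\lambda+\mathsf m/\bar a$ and $\vartheta'_e=\avg\vartheta_{e-z}$. The form with data $(R,\lambda',\vartheta')$ is
\[
\avg\Big[(\psi_z/\psi_0)^4\big(\Tc_z(v)-\tfrac{\mathsf m}{\bar a}\mathcal S_z(v)\big)\Big].
\]
The difference inside is $O(\delta)\|v\|_{\rho,z}^2$, and $\psi_z/\psi_0=1+O(\eta)$. The form is therefore $O(\eta\delta)$, which is \eqref{ind} for $j+1$. The first step changes $\lambda$ by $O(1)$ and each later step by $o(1)$, which gives the bound on $\lambda$.
\end{proof}

\subsection{The exceptional boxes}

A large torus contains many boxes where \eqref{ind} fails. We show that the current does not concentrate on them.

\begin{lem}\label{bad}
Consider the weights $Wa$ on $\T_N$. Let $W\le R\le|N|/10$, with $R$ at most a fixed power of $W$, and let $B(z)=\Lambda_R^+(z)$ for $z\in\Gamma/N\Z[\ii]$. Let $\Ac_z$ be events such that $\Q_g(\Ac_z\mid\G_{B(z)})$ is bounded by a negligible constant. Then, for every $K$ and large $W$,
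\[
\sum_z\E_g\Big[\one_{\Ac_z}\sum_{e\in E,\,e\subset B(z)}J_e^2\Big]\le W^{-K}\,\E_g\sum_{e\in E}J_e^2 .
\]
\end{lem}

\begin{proof}
Fix $z$. For $k\ge0$ let $R_k=2^kR$, and let $B_k$ be the image of $\Lambda^+_{R_k}(z)$ in the torus. Write $\G_k=\G_{B_k}$, $Z_k=Z_{B_k}$ and $X_k=\sum_{e\in E,\,e\subset B_k}J_e^2$. We first compare $X_k$ with a $\G_k$-measurable quantity.

For $B=B_k$ put
\[
\hat f=\frac{f^B}{\|g^B\|_1},\qquad\hat\psi=\frac{\psi_B}{\scal{\hat g}{\psi_B}},\qquad d=\hat f-\scal{\hat f}1\hat g .
\]
The vector $d$ is $\G_k$-measurable, and $Z_k^{-1}\le\hat\psi\le Z_k$. By \eqref{schur}, $\Lc_{c^B}v_B=d'\hat\psi$, where $d'=d-\scal d{\hat\psi}\hat g$. Conversely $d=d'-\scal{d'}1\hat g$. Therefore
\[
(2Z_k)^{-1}\|d\|_1\le\|\Lc_{c^B}v_B\|_1\le2Z_k\|d\|_1 .
\]
Now $\osc_Bv\le\|\Lc_{c^B}v_B\|_1\max_{B\times B}\Rc$, and $\Rc\le R_k/\min_B\psi^2$ on $B\times B$. Hence
\[
X_0\le X_k\le R_k^C\,Z_k^6\,\|d\|_1^2 .
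\]
In the other direction, $\osc_Bv\le|B|X_k^{1/2}/\min_B\psi^2$. So on the $\G_k$-measurable event $\Omega_k=\{\max_{x,y}W^{B}_{xy}\le2R_k^3\}$ we have
\[
\|d\|_1^2\le R_k^C\,Z_k^6\,X_k .
\]
Dividing by $Z_k^6$ and using Jensen's inequality, we get $\|d\|_1^2\le R_k^C\,\E_g[Z_k^6|\G_k]\,\E_g[X_k|\G_k]$ on $\Omega_k$. By the Cauchy--Schwarz inequality, for any event $\Ac$,
\begin{equation}\label{insens}
\E_g[\one_\Ac X_0|\G_k]\le R_k^{C}\;\E_g[Z_k^{12}|\G_k]\;\Q_g(\Ac|\G_k)^{1/2}\;\E_g[X_k|\G_k]\qquad\text{on }\Omega_k .
\end{equation}

Let $\Omega_k'=\{\max_{B_k}\beta\le R_k^3\}$. The Schur complement of $H$ on $B_k$ is positive semi-definite, with diagonal at most $2\beta$, so $\Omega_k'\subset\Omega_k$. Since the torus is finite, $\Omega'_k$ holds for all large $k$. Considering the first $k$ for which it holds, we find
\[
\one_{\Ac_z}\le\one_{\Ac_z\cap\Omega_0}+\sum_{k\ge1}\one_{\Omega_k\setminus\Omega'_{k-1}} .
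\]
By \eqref{insens} and Lemma~\ref{osc}, the first term contributes a negligible multiple of $\E_gX_0$.

Let $k\ge1$. The weights of $\bW^{B_k}$ at the vertices of $B_{k-1}$ are still $Wa$. By Lemma~\ref{cond} and \eqref{laplace}, $\E_g[e^{\beta_x/2}|\G_k]\le e^{CW}$ at these vertices. As $R\ge W$, the conditional probability that $\Omega'_{k-1}$ fails is at most $e^{-R_k^3/C}$. Next, $\log Z_k\le CR_k\max|t_e|$, the maximum being over the edges of $B_k$ of weight at least $1$. So \eqref{normal} gives $\E_g[Z_k^{12}|\G_k]\le e^{CR_k^2}$. By \eqref{insens}, the $k$-th term contributes at most $e^{-R_k^3/C}\E_gX_k$, with a new $C$.

Finally sum over $z$. Each edge lies in $B_k$ for at most $CR_k^2$ values of $z$, and the lemma follows.
\end{proof}

\subsection{A differential inequality and its integration}

Write $\Phi=\Phi(Wa^s)$. By \eqref{Q}, this function of $(W,s)$ is $C^1$ for $0<s<1$ and continuous for $0\le s\le1$. We claim that for each $K$ there is $A$ such that, for large $W$ and $0<s<1$, some $\lambda\in[-C,C]$ satisfies
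\begin{equation}\label{CS}
|\partial_s\Phi-\lambda W\partial_W\Phi|\le W^{-K}\big(|\partial_W\Phi|+1\big)
\end{equation}
for all tori, all $W^A$-slow $g$, all $|f|\le g$ and all $F\in\mathcal F$.

First, if $g$ is $L$-slow and $L$ is a power of $W$, then \eqref{flat} for the boxes $\Lambda_{L/4}(x)$ gives
\begin{equation}\label{atoms}
\E_g\sum_x\Big(\frac{g_x\psi_x}{\scal g\psi}\Big)^2=\sum_xg_x\,\E_x\frac{g_x\psi_x}{\scal g\psi}\le\frac C{L^2}.
\end{equation}
In particular $\E_g\sum\sigma_x^2\le CL^{-2}$.

Take $(R,\lambda,\vartheta)$ from Lemma~\ref{lln} with $j$ large, and put $\delta=\eta^j$ and $B(z)=\Lambda^+_{3R}(z)$. Let $\Ac_z$ be the event that $Z_{B(z)}>1+\eta$ or that \eqref{ind} fails at $z$. The network $\bW^{B(z)}$ contains $\Lambda_{2R}(z)$, and by \eqref{schur} it gives the same values of $\kappa_e$. By Lemmas~\ref{cond}, \ref{osc} and~\ref{lln}, the events $\Ac_z$ satisfy the hypothesis of Lemma~\ref{bad}, with $3R$ in place of $R$.

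Outside $\Ac_z$, write $v=v'+v''$, where $v'$ is the $c$-harmonic replacement of $v$ in $\Lambda_R(z)$. The Poincar\'e inequality gives $\psi_z^2\|v''\|_{R,z}\le R\max_{B(z)}|\sigma|$. The form $\Tc_z$ is bounded by $C\|\cdot\|^2_{R,z}$ on all functions, and \eqref{ind} applies to $v'$. Hence
\[
\Big|\sum_e\vartheta_{e-z}(b_e-\lambda a_e)\kappa_eJ_e^2\Big|=\psi_z^4|\Tc_z(v)|\le\frac{C\delta}{R^2}\sum_{e\subset B(z)}J_e^2+\frac{CR^2}\delta\max_{B(z)}\sigma^2 .
\]
Outside $\Ac_z$ we also have, by \eqref{ell},
\[
\sum_e\vartheta_{e-z}J_e^2\le\frac C{R^2}\sum_{e\subset\Lambda_R(z)}a_e\kappa_eJ_e^2 .
\]
Sum both inequalities over $z$, using Lemma~\ref{bad} on the events $\Ac_z$. We obtain
\[
\E_g\Big|\sum_e(b_e-\lambda a_e)\kappa_eJ_e^2\Big|\le C\delta\,\E_g\sum_eJ_e^2+\frac{CR^4}{\delta L^2},\qquad\E_g\sum_eJ_e^2\le C\,\E_g\sum_ea_e\kappa_eJ_e^2 .
\]
By Proposition~\ref{deriv}, the left side of \eqref{CS} is at most $2W$ times the first expectation, and the last expectation is at most $2|\partial_W\Phi|$. Choosing $j$ large, and then $L=W^A$ large, proves \eqref{CS}.

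Let $I(W,s)$ be the set of all $\lambda\in[-C,C]$ for which \eqref{CS} holds for all the data listed there, and put $I=[-C,C]$ for $s\in\{0,1\}$. These sets are non-empty compact intervals. The graph of $I$ is closed, because slowness is defined by strict inequalities. A differential inclusion whose right side is locally bounded, with closed graph and non-empty convex values, has absolutely continuous solutions \cite[\S7]{F}. So we can solve
\[
\frac{d}{ds}W^\pm(s)\in-W^\pm(s)\,I(W^\pm(s),s)\pm W^\pm(s)^{-K},\qquad W^\pm(0)=W .
\]
The solutions remain within a constant factor of $W$ on $[0,1]$. Since $\partial_W\Phi\le0$, \eqref{CS} gives $d\Phi/ds\le W^+(s)^{-K}$ along $W^+$ and $d\Phi/ds\ge-W^-(s)^{-K}$ along $W^-$. Put $W^\pm=W^\pm(1)$. After increasing $K$ and $A$ to absorb constants, this is the first assertion of Theorem~\ref{comp}.

If $|N|\le W^{A'}$, then \eqref{energy} and Lemma~\ref{osc} give $|\partial_W\Phi|\le1$. Hence $|d\Phi/ds|\le3W^\pm(s)^{-K}$ along both curves, and the second assertion follows.\qed

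\section{Proof of Theorem~\ref{run}}\label{s:run}

We assume at first only that $10\le|N|\le W^{A'}$. All constants in this section are absolute, once $W$ is large in terms of $A'$. Normalize $\psi$ to have spatial mean $1$ and put $\xi=\psi-1$. By Lemma~\ref{osc} and \eqref{energy}, the event $\{Z_{\T_N}>1+\eta\}$ contributes negligibly to all the expectations below. Pointwise estimates are made on its complement, where $|\xi|\le\eta$.

Write $\xi_x=\sum_{q\ne0}\hat\xi(q)e^{\ii q\cdot x}$, the momenta of the torus being taken in $(-\pi,\pi]^2$. Set
\[
S_q=\E_g|\hat\xi(q)|^2,\qquad d(q)=\big(2\sin\tfrac{q_1}2,\,2\sin\tfrac{q_2}2\big),\qquad\gamma(q)=\frac1{|N|^2|d(q)|^2}.
\]
Then $\sum_{q\ne0}\gamma(q)=\frac1{2\pi}\log|N|+O(1)$ and $\sum_{q\ne0}\gamma(q)^2=O(1)$. The law of $\xi$ is invariant under translations and quarter turns.

\emph{The variance of the field.} The resistance from $0$ to $x$ for unit weights is $\Rc_0(x)=2\sum_q(1-\cos q\cdot x)\gamma(q)$. By \eqref{normal}, $\E_g(\xi_x-\xi_0)^2=(1+O(\eta))\Rc_0(x)/W$. Averaging over $x$, or taking $x$ adjacent to $0$, we get
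\begin{equation}\label{var}
\sum_qS_q=\frac{\log|N|}{2\pi W}+O(1/W),\qquad\sum_q|q|^2S_q=O(1/W).
\end{equation}

\emph{The current.} Fix a momentum $k\ne0$ and take $f_x=e^{\ii k\cdot x}g_x$, so that $Y=\hat\xi(-k)$. Put $I=WJ$. Proposition~\ref{deriv}, applied to the real and imaginary parts, gives
\[
-W^2\partial_WS_k=\E_g\sum_e\kappa_e|I_e|^2 .
\]
Let $P$ be the orthogonal projection of $\ell^2(\text{edges})$ onto divergence free fields. Let $I_0=\nabla(-\Delta)^{-1}\sigma$ and $\alpha_e=(\psi_x\psi_y)^{-1}-1$. Then $I-I_0$ is divergence free and $(1+\alpha)I$ is a gradient. Hence
\begin{equation}\label{pyth}
I=I_0-P\alpha I,\qquad\|I\|^2=\|I_0\|^2+\|P\alpha I\|^2,
\end{equation}
and by Parseval's identity
\begin{equation}\label{I0}
\|I_0\|^2=\sum_{q\ne0}\gamma(q)\big|\one_{q=k}+\hat\xi(q-k)-Y\hat\xi(q)\big|^2 ,
\end{equation}
with $\hat\xi(0)=0$. Thus $\|I\|^2\le C(\gamma(k)+\eta^2)$. At fixed $N$, $S_k\to0$ as $W\to\infty$. Integrating in the weight from $W$ to $\infty$, we obtain
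\begin{equation}\label{spec}
S_q\le C\,\frac{\gamma(q)+\eta^2}W\qquad\text{for all }q\ne0 .
\end{equation}

\emph{The second order.} Now let $k=2\pi N/|N|^2$. This is a non-zero momentum of minimal length, and $S_k=S(N,W)$. The term $q=k$ of \eqref{I0} is $\gamma(k)(1-|Y|^2)^2$. By \eqref{spec}, and since $\eta^2\log|N|\to0$,
\[
\E_g\|I_0\|^2=\gamma(k)+O\Big(S_k+\sum_{q\ne0,k}\gamma(q)S_{q-k}\Big)=\gamma(k)+O(1/W).
\]
Let $I_*=\gamma(k)\nabla e^{\ii k\cdot x}$. Then $\|I_*\|^2=\gamma(k)$ and $\|I-I_*\|\le C\eta$. As $\alpha_e=-(\xi_x+\xi_y)+O(\eta^2)$,
\[
\E_g\|P\alpha I\|^2=\E_g\big\|P\big((\xi_x+\xi_y)I_*\big)\big\|^2+O(\eta^3)=\gamma(k)\sum_qS_q\,\omega(q)+O(1/W).
\]
Here $\omega(q)$ is the squared length of the component orthogonal to $d(q+k)$ of the vector with coordinates $2\cos(q_j/2)\,d_j(k)/|d(k)|$, $j=1,2$. This is seen by taking Fourier transforms with each edge placed at its midpoint. Consequently
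\[
\omega(q)=4\sin^2\angle(q,k)+O\big(|q|^2+|k|/|q|\big).
\]
By quarter-turn invariance, the main term contributes $2\sum_qS_q$, up to boundary momenta which are covered by the error $|q|^2$. That error contributes $O(1/W)$ by \eqref{var}. So does the error $|k|/|q|$: use \eqref{spec} for $|q|\le W^{1/10}|k|$, and \eqref{var} for the other momenta.

Finally, $1-\kappa_e\le C(t_e^2+1/w_e)$. This is $O(\eta^2)$ pointwise and $O(1/W)$ in expectation. With $|I_e|^2\le2|I_{*e}|^2+2|I_e-I_{*e}|^2$ we get $\E_g\sum_e(1-\kappa_e)|I_e|^2=O(1/W)$. Collecting terms in \eqref{pyth},
\[
-\partial_WS_k=\frac{\gamma(k)}{W^2}\Big(1+\frac{\log|N|}{\pi W}+O(1/W)\Big),\qquad
S_k=\frac{\gamma(k)}W\Big(1+\frac{\log|N|}{2\pi W}+O(1/W)\Big),
\]
where the second formula follows by integrating the first. If $|N|\ge W$, then $4\pi^2\gamma(k)=1+O(W^{-2})$. Both estimates of the theorem follow, since the logarithms cancel in $\partial_W\Theta=-\partial_WS_k/(4\pi^2S_k^2)$.\qed

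\section{Proof of Theorem~\ref{main}}\label{s:main}

Fix a Lipschitz function $h:\R^2\to[-1,1]$. For a small complex mesh $\zeta\ne0$, let $g^\zeta$ be the probability vector on $\Z^2$ proportional to $\gf(\zeta x)$, and let $f^\zeta_x=h(\zeta x)g_x^\zeta$. Write $\Phi(\zeta,W)$ for the corresponding functional on $\Z^2$ with nearest neighbour weights $W$. All estimates on it will be uniform in $F\in\mathcal F$.

By Appendix~\ref{a:vol}, $\Phi(\zeta,W)$ is the limit of the functionals on large tori, with $f^\zeta$ and $g^\zeta$ periodized. The periodized $g^\zeta$ is $L$-slow if $|\zeta|<1/L$. So the first assertion of Theorem~\ref{comp} applies on $\Z^2$, and $\Phi(\zeta,W)$ is non-increasing in $W$. By \eqref{lip},
\begin{equation}\label{mesh}
|\Phi(\zeta',W)-\Phi(\zeta,W)|\le C|\zeta'/\zeta-1| .
\end{equation}

\subsection{Change of mesh}

Let $m\in\Z[\ii]$ with $|m|^2$ odd. In the range of Theorem~\ref{run}, define $T=T_{m,N}(W)$ by
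\[
\Theta(N,T)=\Theta(mN,W).
\]
That theorem shows that $T$ is well defined, that $T=W+O(1)$, and that for large $W$
\begin{equation}\label{Tprime}
|\partial_WT-1|\le3C_0/W .
\end{equation}

\begin{prop}\label{step}
For each such $m$ and each $K\ge1$ there is an integer $A\ge2$ with the following property. Let $A'>A$ and let $W$ be large. Let $N$ be a multiple of $|m|^2$ with $W^A<|N|\le W^{A'}$, and let $|\zeta|<W^{-A}$. Then
\[
\Phi(m\zeta,T+W^{-K})-W^{-K}\le\Phi(\zeta,W)\le\Phi(m\zeta,T-W^{-K})+W^{-K}.
\]
Moreover $T=W-\frac1{2\pi}\log|m|+o(1)$ as $W\to\infty$.
\end{prop}

\begin{proof}
Since $2$ is invertible modulo $m$, quarter turns act freely on the non-zero classes of $\Z[\ii]/m\Z[\ii]$. Choose a quarter-turn invariant set $D\ni0$ of representatives. Let $a^0$ be the nearest neighbour family. Let $a^1$ give weight $1$ to the edges of the square lattice $m\Z[\ii]$ and to the pendant edges $\{z,z+y\}$, where $z\in m\Z[\ii]$ and $y\in D\setminus\{0\}$. This family is admissible.

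For the weights $W'a^1$, with $W'\asymp W$, the density \eqref{Q} of $\Q_0$ factorizes. The field on the coarse lattice is the nearest neighbour field of weight $W'$. The ratios $\psi_{z+y}/\psi_z$ are independent of it and of one another, with mean $1$ and variance $1/W'$. Let $\bar f,\bar g$ be the sums of $f,g$ over the blocks $z+D$. If $g$ is $L$-slow, then replacing $(f,g)$ by $(\bar f,\bar g)$ on the coarse lattice changes $\Phi$ by at most
\[
C\,\E_0\Big(\sum_z\bar g_z^2\psi_z^2\Big)^{1/2}=C\,\E_{\bar g}\Big(\sum_z\frac{\bar g_z^2\psi_z^2}{\scal{\bar g}\psi^2}\Big)^{1/2}\le\frac CL,
\]
by \eqref{atoms}. The block sums of $f^\zeta,g^\zeta$ differ from $f^{m\zeta},g^{m\zeta}$ by $O(|\zeta|)$ in $\ell^1$. Likewise, the block sums of the vectors defining $S(mN,\cdot)$ differ from those defining $S(N,\cdot)$ by $O(1/|N|)$.

Apply Theorem~\ref{comp} with $K+3$. Its two assertions give
\begin{gather*}
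\Phi(m\zeta,W^+)-CW^{-K-3}\le\Phi(\zeta,W)\le\Phi(m\zeta,W^-)+CW^{-K-3},\\
|S(N,W^\pm)-S(mN,W)|\le CW^{-K-3}.
\end{gather*}
By Theorem~\ref{run}, $-\partial_WS(N,\cdot)\asymp W^{-2}$ on $[W/C,CW]$. Hence $|W^\pm-T|\le CW^{-K-1}$, and the inequalities follow by monotonicity.

Since $W^\pm$ do not depend on $N$, $T_{m,N}(W)$ depends on $N$ only up to $o(1)$. Fix $n$ and apply $T_{m,m^{n-1}N},\dots,T_{m,N}$ successively to $W$. By \eqref{Tprime}, the result is $W'=W-n(W-T)+o(1)$, and it satisfies $\Theta(N,W')=\Theta(m^nN,W)$. Theorem~\ref{run} gives
\[
n\,\big|W-T-\tfrac1{2\pi}\log|m|\big|\le2C_0+o(1).
\]
As $n$ is arbitrary, the last assertion follows.
\end{proof}

\begin{lem}\label{cov}
Consider sequences such that $W\to\infty$, $\log(1/|\zeta|)/\log W\to\infty$, $\zeta'/\zeta\to r\in\mathbb C\setminus\{0\}$ and $W'-W\to-\frac1{2\pi}\log|r|$. Then $\Phi(\zeta',W')-\Phi(\zeta,W)\to0$.
\end{lem}

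\begin{proof}
Quotients of Gaussian integers of odd norm are dense in $\mathbb C$. Choose such a quotient $r_1=m/m'$ close to $r$, with $|r_1|>|r|$. Apply Proposition~\ref{step} at mesh $\zeta/m'$, once with $m'$ and once with $m$. For each fixed $\delta>0$ we obtain
\[
\Phi(\zeta,W)\ge\Phi\Big(\frac\zeta{m'},W+\frac{\log|m'|}{2\pi}+\delta\Big)-o(1)\ge\Phi\Big(r_1\zeta,W-\frac{\log|r_1|}{2\pi}+2\delta\Big)-o(1).
\]
For small $\delta$ the last weight is eventually below $W'$. By monotonicity and \eqref{mesh}, $\Phi(\zeta,W)\ge\Phi(\zeta',W')-C|r_1/r-1|-o(1)$. Let $r_1\to r$, and then exchange the two sequences.
\end{proof}

\subsection{Convergence, rotation invariance and universality}

Take $m=3$ and $l=\frac{\log3}{2\pi}$. Put $C_1=12C_0/l$, fix $K>C_1+4$, and let $A$ be given by Proposition~\ref{step}. For large $n$, the proposition applies to $T_n=T_{3,\,9n^{A+1}}$ on $[nl/4,4nl]$, and $T_n'\le1+C_1/n$ there. Start from $W_{n_0}=n_0l$ with $n_0$ large, and define $W_{n+1}$ by
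\[
T_n(W_{n+1})=W_n .
\]
Then $W_{n+1}-W_n\to l$. The sequence does not depend on $h$ or $F$.

Let $n>k$ with $k$ large, and let $0<\theta\le3^kk^{-A}$. Apply Proposition~\ref{step} successively at the meshes $3^{-n}\theta,\dots,3^{-k-1}\theta$. The accumulated error $e_j$ on the weight at mesh $3^{-j}\theta$ satisfies $e_n=0$ and $e_j\le(1+C_1/j)e_{j+1}+Cj^{-K}$. Hence
\[
e_k\le C\sum_{j\ge k}(j/k)^{C_1}j^{-K}\le Ck^{-3}.
\]
The additive errors also sum to at most $Ck^{-3}$. Uniformly in $n>k$, we get
\begin{equation}\label{sand}
\Phi(3^{-k}\theta,W_k+Ck^{-3})-Ck^{-3}\le\Phi(3^{-n}\theta,W_n)\le\Phi(3^{-k}\theta,W_k-Ck^{-3})+Ck^{-3}.
\end{equation}
For $\theta=1$, the difference of the two bounds tends to $0$ as $k\to\infty$, by Lemma~\ref{cov} with $r=1$. So $\Phi(3^{-n},W_n)$ is a Cauchy sequence; call its limit $\Phi_\infty$. Define
\[
W(\varepsilon)=W_n+\frac1{2\pi}\log\frac{3^{-n}}\varepsilon\qquad\text{for }3^{-n-1}<\varepsilon\le3^{-n}.
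\]
Then $W(\varepsilon)\sim\frac1{2\pi}\log\frac1\varepsilon$. Lemma~\ref{cov}, applied along subsequences on which $3^n\zeta$ converges, gives
\begin{equation}\label{conv}
\Phi(\zeta,W(|\zeta|))\longrightarrow\Phi_\infty\qquad\text{as }\zeta\to0\text{ in }\mathbb C .
\end{equation}

Now let $a$ be admissible. Apply Theorem~\ref{comp} with $K=3$, $a^0=a$, and $a^1$ the nearest neighbour family. Choose $|N|$ of the order of a large fixed power of $W(\varepsilon)$, and let $S_a$ be the analogue of $S$ for the weights $Wa$. For $W\asymp W(\varepsilon)$ we have
\[
S_a(N,W)=S(N,W^\pm)+O(W^{-3}),
\]
so that $WS_a(N,W)$ lies between two positive constants depending only on $a$. By continuity, some $W=W_a(\varepsilon)\asymp W(\varepsilon)$ satisfies $S_a(N,W)=S(N,W(\varepsilon))$. For this value, Theorem~\ref{run} gives $W^\pm=W(\varepsilon)+o(1)$. By Theorem~\ref{comp} and Lemma~\ref{cov}, the functional with weights $W_a(\varepsilon)a$ and mesh $\varepsilon$ also converges to $\Phi_\infty$.

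It remains to pass from functionals to measures, along any of these families. Write $\mu_\zeta$ for the normalized measure at mesh $\zeta$, so that $Y=\int h\gf\,d\mu_\zeta$. Under $\Q_{g^\zeta}$, the mean of $\gf\mu_\zeta$ is $\sum_xg^\zeta_x\delta_{\zeta x}$, so the laws of $\mu_\zeta$ are tight in $\mathcal M$. The class $\mathcal F$ and the affine functions span $C^2([-1,1])$. Hence $Y$ converges in law for every $h$. It follows that $\mu_\zeta$ converges in law under $\Q_{g^\zeta}$, to a limit determined by the numbers $\Phi_\infty$.

Let $\varphi$ be a continuous probability density supported in the disc of radius $\delta$, and discretize it like $\gf$. The density of $\Q_{\varphi^\zeta}$ with respect to $\Q_{g^\zeta}$ is $(1+o(1))\int\varphi\,d\mu_\zeta$. This integral is a bounded continuous function on $\mathcal M$, so $\mu_\zeta$ also converges under $\Q_{\varphi^\zeta}$.

For $x\in p\Z^2$, $\Q_x$ is a translate of $\Q_0$. For $|x-x'|\le p$, the total variation distance between $\Q_x$ and $\Q_{x'}$ is at most $\E_x|\psi_{x'}/\psi_x-1|$, which tends to $0$ by \eqref{normal}. A translation by $O(\delta)$, followed by normalization, moves $\gf\mu_\zeta$ by $O(\delta)$ in the bounded Lipschitz metric, which is complete. So the laws of $\mu_\zeta$ under $\Q_0$ and under $\Q_{\varphi^\zeta}$ are at Prokhorov distance $O(\delta)+o(1)$. Since $\delta$ is arbitrary, $\mu_\zeta$ converges in law under $\Q_0$, to a limit $\mu$ that is the same for all our families.

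This proves i) and iii). Multiplying $\zeta$ by a complex number of modulus one rotates $\mu_\zeta$, so \eqref{conv} also gives ii).

\subsection{Asymptotic freedom}

Assume $\int h\gf=0$, and let $\mathsf v$ be $1/2\pi$ times the variance in iv). For $\delta\le1$, $Y_\delta$ is a continuous function of $(X,\mu)$. By i) and translation invariance,
\[
\E F(Y_\delta)=\lim_{n\to\infty}\Phi(3^{-n}/\delta,W_n),\qquad\E Y_\delta=0 .
\]
Apply \eqref{sand} with $\theta=1/\delta$ and with the least $k$ allowed there. As $\delta\to0$, we have $W_k\sim\frac1{2\pi}\log\frac1\delta$, and the mesh $\zeta=3^{-k}/\delta$ is of order $W_k^{-A}$.

Let $G$ be smooth on $\R$, with $G(0)=G'(0)=0$ and $1\le G''\le3$. Then $F(y)=G(\sqrt{W_k}\,y)/W_k$ belongs to $\mathcal F$, and the errors in \eqref{sand} are $o(1/W_k)$. It therefore suffices to prove that, at mesh $\zeta$ and weight $W=W_k+o(1)$,
\begin{equation}\label{clt}
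\E_gG(\sqrt{W_k}\,Y)\longrightarrow\E G(\sqrt{\mathsf v}\,\mathcal N),
\end{equation}
where $\mathcal N$ is a standard Gaussian variable.

Let $B=\Lambda_{W/\zeta}$. By \eqref{lip}, restricting $f^\zeta,g^\zeta$ to $B$ and renormalizing has a negligible effect; call the resulting vectors $f,g$. Work on a large torus and condition on $\G_B$. By Lemma~\ref{cond} we are left with the network $\bW^B$, which is the box with additional edges between boundary vertices. Put $\bar y=\sum f_x=O(\zeta)$ and $\sigma_0=f-\bar yg$.

The number $W\scal{\sigma_0}{\Lc_{\bW^B}^{-1}\sigma_0}$ lies between the energies of $\sigma_0$ in the wired and in the free box with unit weights. Both tend to $\mathsf v$. Indeed, by the asymptotics of the potential kernel, the potential of $\sigma_0$ in $\Z^2$ has energy $\mathsf v+o(1)$. Near the boundary of $B$ it is $O(1/W)$, and its flux through that boundary has $\ell^1$ norm $O(1/W)$. So adapting it to either boundary condition costs $o(1)$.

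Now consider the weights $\bW^B/\tau$, for $0<\tau\le1$. By Lemma~\ref{osc}, outside a negligible event, $Z_B\le1+\eta$, $\|\sigma-\sigma_0\|_1=O(\eta)$, and $\kappa_e=1+O(\eta)$ for all pairs $e$. By \eqref{energy},
\[
\mathsf v_\tau:=\frac{W_k}{\tau^2}\sum_eW_e^B\kappa_eJ_e^2\longrightarrow\mathsf v
\]
in $L^1$, uniformly in $\tau$ and in the conditioning. Let $G_\tau(y)=\E G(y+\sqrt{(1-\tau)\mathsf v}\,\mathcal N)$ and $\tilde Y=\sqrt{W_k}(Y-\bar y)$. Proposition~\ref{deriv} and the heat equation give
\[
\frac d{d\tau}\E_gG_\tau(\tilde Y)=\frac12\E_g\big[G_\tau''(\tilde Y)(\mathsf v_\tau-\mathsf v)\big]=o(1).
\]
As $\tau\to0$, the bounded variable $\tilde Y$ tends to $0$ in probability. Integrating over $(0,1)$ proves \eqref{clt}, and hence iv).\qed

\appendix
\section{Proof of Lemma~\ref{elliptic}}\label{a:ell}

By \eqref{ell}, the Caccioppoli and Poincar\'e inequalities hold with constants independent of $s$, after enlarging the domains by a bounded amount.

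For i) we use Widman's hole filling \cite{Wi}. Normalize $c$ to be comparable to $a$, and let $\mathcal E(\rho)$ be the energy of $v$ in the box of radius $\rho$ about an endpoint of $e$. Caccioppoli's inequality, followed by Poincar\'e's inequality in an annulus, gives $\mathcal E(\rho)\le C(\mathcal E(4\rho)-\mathcal E(\rho))$ for $C\le\rho\le R/32$. Thus $\mathcal E(\rho)\le\frac C{C+1}\mathcal E(4\rho)$. In dimension two, Caccioppoli's inequality also gives $\mathcal E(R/8)\le C(\osc v)^2$. Iteration and \eqref{ell} conclude the proof.

For ii), the Laplacian of $a$ on $\Z^2/\Gamma$ has a spectral gap uniform in $s$. This gives existence, uniqueness and the gradient bound. The energy of $\phi_q$ is a quadratic form in $q$ invariant under the quarter turn, so it is a multiple of $|q|^2$. The lower bound follows from \eqref{ell}, because $\phi_q$ increases by $pq_j$ across a period in direction $j$.

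Part iii) is a discrete case of the regularity theory of Avellaneda and Lin \cite{AL}. Let $D=(D_1,D_2)$ be the difference operators along the two generators of $\Gamma$. They preserve $a$-harmonicity. By repeated use of Caccioppoli's inequality, the mean square of $D^kv$ on $\Lambda_{R/2}$ is at most $CR^{2-2k}$ for $1\le k\le4$. The discrete Sobolev inequality on each coset of $\Gamma$ then gives $|Dv|+R|D^2v|\le C$ on $\Lambda_{2R/5}$.

If $\varphi$ is $a$-harmonic within distance $C$ of $e$, then
\begin{equation}\label{cell}
|\nabla_e\varphi|\le C\max_{\mathrm{dist}(x,e)\le C}|D\varphi(x)| .
\end{equation}
Indeed, let $M$ be this maximum, and extend periodically the restriction of $\varphi$ to a period cell meeting $e$. Near the cell, the extension differs from $\varphi$ by $O(M)$, so its Laplacian is $O(M)$. By the spectral gap it is constant up to $O(M)$, which proves \eqref{cell}.

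Applying \eqref{cell} to $Dv$ gives $|\nabla Dv|\le C/R$. Set $q(z)=Dv(z)/p$. Then $D(v-\phi_{q(z)})=Dv-Dv(z)$, and a second application of \eqref{cell} proves iii).\qed

\section{The infinite volume limit}\label{a:vol}

Let $a$ be admissible. Sabot and Zeng \cite{SZ} construct a potential $\beta$ on $\Z^2$ with Laplace transform \eqref{laplace}, and the mixing field $\psi$ as an a.s.\ limit of the fields of wired boxes. By \cite{P}, the VRJP is recurrent whenever the electrical network with the same weights is recurrent, which is the case for $Wa$. In the recurrent case, \cite[Theorem 1]{SZ} identifies $\psi$ as the increasing limit of the functions $\psi^{[n]}$ that solve $(2\beta-Wa)\psi^{[n]}=0$ in $\Lambda_n\setminus\{0\}$, equal $1$ at $0$, and vanish outside $\Lambda_n$.

For fixed $x$, apply \eqref{normal} along a path from $0$ to $x$. By H\"older's inequality, the wired approximations of $\psi_x$ are bounded in $L^2$. Hence $\E\psi_x=1$.

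Let $\psi^N$ be the field of law $\Q_0$ on $\T_N$. For $|N|$ large compared with $n$, \eqref{laplace} allows us to couple the two potentials so that they agree on $\Lambda_n\setminus\{0\}$. Both $\psi^N_x$ and $\psi_x$ then dominate $\psi_x^{[n]}$ and have mean $1$, so that
\[
\E|\psi^N_x-\psi_x|\le2\big(1-\E\psi_x^{[n]}\big).
\]
The right side tends to $0$ as $n\to\infty$. By dominated convergence, $\scal f{\psi^N}\to\scal f\psi$ in $L^1$ for every $f\in\ell^1(\Z^2)$, where $\psi^N$ is extended periodically. The functionals $\Phi$ and the identity $\Q_x=\psi_x\Q_0$ therefore pass to the limit.

\begin{thebibliography}{99}
\bibitem{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63, 1991.
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40, 1987.
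\bibitem{DMR} M. Disertori, F. Merkl and S. Rolles. The non-linear supersymmetric hyperbolic sigma model on a complete graph with hierarchical interactions. \emph{ALEA} 19, 2022.
\bibitem{DSZ} M. Disertori, T. Spencer and M. R. Zirnbauer. Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model. \emph{Comm. Math. Phys.} 300, 2010.
\bibitem{F} A. F. Filippov. \emph{Differential Equations with Discontinuous Righthand Sides}. Kluwer, 1988.
\bibitem{GK} K. Gaw\c edzki and A. Kupiainen. Continuum limit of the hierarchical $O(N)$ non-linear $\sigma$-model. \emph{Comm. Math. Phys.} 106, 1986.
\bibitem{HWZ} Y. Huang, J. Wang and X. Zeng. Fine-graining and continuous space scaling limit of the $H^{2|2}$ model on the hierarchical lattice. arXiv:2512.02766.
\bibitem{KP} G. Kozma and R. Peled. Power-law decay of weights and recurrence of the two-dimensional VRJP. \emph{Electron. J. Probab.} 26, 2021.
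\bibitem{LW} G. Letac and J. Weso\l owski. Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral. \emph{J. Multivariate Anal.} 175, 2020.
\bibitem{LST} T. Lupu, C. Sabot and P. Tarr\`es. Fine mesh limit of the VRJP in dimension one and Bass--Burdzy flow. \emph{Probab. Theory Related Fields} 177, 2020.
\bibitem{LWW} M. L\"uscher, P. Weisz and U. Wolff. A numerical method to compute the running coupling in asymptotically free theories. \emph{Nuclear Phys. B} 359, 1991.
\bibitem{OAI} OpenAI. The canonical massive continuum limit of the two-dimensional $O(3)$ model. Preprint, github.com/openai/math, 2026.
\bibitem{Pol} A. M. Polyakov. Interaction of Goldstone particles in two dimensions. Applications to ferromagnets and massive Yang--Mills fields. \emph{Phys. Lett. B} 59, 1975.
\bibitem{P} R. Poudevigne. Monotonicity and phase transition for the VRJP and the ERRW. \emph{J. Eur. Math. Soc.} 26, 2024.
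\bibitem{RS} V. Rapenne and C. Sabot. A continuous random operator associated with the Vertex Reinforced Jump Process on the circle and the real line. arXiv:2308.01120.
\bibitem{S} C. Sabot. Polynomial localization of the 2D-Vertex Reinforced Jump Process. \emph{Electron. Commun. Probab.} 26, 2021.
\bibitem{ST} C. Sabot and P. Tarr\`es. Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model. \emph{J. Eur. Math. Soc.} 17, 2015.
\bibitem{STZ} C. Sabot, P. Tarr\`es and X. Zeng. The Vertex Reinforced Jump Process and a random Schr\"odinger operator on finite graphs. \emph{Ann. Probab.} 45, 2017.
\bibitem{SZ} C. Sabot and X. Zeng. A random Schr\"odinger operator associated with the Vertex Reinforced Jump Process on infinite graphs. \emph{J. Amer. Math. Soc.} 32, 2019.
\bibitem{Wi} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5, 1971.
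\bibitem{Z} M. R. Zirnbauer. Fourier analysis on a hyperbolic supermanifold with constant curvature. \emph{Comm. Math. Phys.} 141, 1991.
\end{thebibliography}
\end{document}
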